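\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\GA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bb}{\boldsymbol{\beta}}
\newcommand{\Kp}{\ensuremath{(\mathrm{K}_p)}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ch}{char}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

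\begin{document}
\title{Nonvanishing of Modular $L$-Functions under Twists of Fixed Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study twists of modular $L$-functions by Dirichlet characters of a fixed order $d$. We show that every elliptic curve over $\QQ$ has infinitely many twists of order $d$ with nonzero central value when $d$ is even, and for all $d\geq2$ when the curve has analytic rank zero or complex multiplication. The remaining cases are reduced to Kato's main conjecture at the central point. We also show that a modular abelian variety of analytic rank zero keeps analytic rank zero over infinitely many $G$-extensions of $\QQ$, for every nontrivial abelian group $G$ of odd order. No hypothesis is made on the residual Galois representations.
\end{abstract}
\maketitle

Let $E/\QQ$ be an elliptic curve and let $d\geq 2$ be an integer. One expects that $L(E,\chi,1)\neq0$ for infinitely many Dirichlet characters $\chi$ of order $d$. For $d=2$ this is classical (see \cite{FH}). For odd prime $d$, the conjectures of David, Fearnley and Kisilevsky \cite{DFK} predict that almost all $\chi$ have this property. However, for $d>2$ the first moment of these values has not been computed, and even producing one such $\chi$ is difficult.

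The known results come from congruences. Fearnley, Kisilevsky and Kuwata \cite{FKK} treated primes $d$ not dividing the algebraic part of $L(E,1)$. Kriz and Nordentoft \cite{KN} introduced horizontal $p$-adic $L$-functions and settled three cases: $d\equiv2\pmod4$ with $d\geq 6$; $d$ even with $E[2]$ irreducible; and $d$ odd with $L(E,1)\neq0$ and $E[p]$ irreducible for some $p\mid d$. They obtained further cases from the mod $p$ Kurihara conjecture. Fischer and Nordentoft \cite{FN} proved simultaneous nonvanishing for finitely many newforms with nonzero central values, provided $d$ has a sufficiently large prime factor. They also showed that a modular abelian variety of analytic rank zero has finitely many points over infinitely many $G$-extensions, provided all prime factors of the order of the abelian group $G$ are sufficiently large. These arguments need \emph{orderly} primes, that is, primes $q\equiv1\pmod p$ whose Frobenius has no eigenvalue $1$ modulo $p$. There are none when $E$ has a rational point of order $p$, and several newforms may have none in common.

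Our aim is to do without orderly primes. In theorem \ref{orderd} we show that finitely many newforms with nonzero central values have infinitely many simultaneously nonvanishing twists of every order $d\geq3$. In fact the central values may vanish, as long as Kato's main conjecture holds at the central point for one suitable prime dividing $d$. Theorem \ref{groups} treats every abelian group of odd order. For elliptic curves we obtain all even $d$ unconditionally, and all $d$ for curves of analytic rank zero, for semistable curves of analytic rank one, and for CM curves of any rank (theorem \ref{summary}). Unlike \cite{KN} and \cite{FN}, we give no lower bound for the number of characters up to a given conductor.

The article is organized as follows. Section \ref{prelim} recalls a lemma of Chevalley--Warning type and the results of Kato that we need. In section \ref{zeta} we show that the central case of the main conjecture persists under twists that satisfy finitely many polynomial congruences. The idea of interpolating the ratio of Kato's class to a determinant over a group ring, while keeping the cyclotomic variable, is due to OpenAI \cite{OA} in the case of quadratic twists of elliptic curves; see also Burungale and Tian \cite{BT2}. The use of a bound on the $p$-adic valuation of $q-1$ at the twisting primes also has its counterpart in \cite{OA}. In sections \ref{blocks}--\ref{lowering} we show that a nonzero Selmer group can be made smaller by such a twist. Here we adapt the principle of Smith \cite{Smith} that an alternating sum of Cassels--Tate pairings over a cube of twists is governed by a Frobenius element. No theorem of \cite{OA}, \cite{BT2} or \cite{Smith} is used. Section \ref{nonvan} combines the two steps, and section \ref{curves} applies the result to elliptic curves.

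\section{Preliminaries}\label{prelim}
A newform is a normalized cuspidal newform of even weight $k\geq2$, with any level and character. We write $L(f)=L(f,k/2)$, and $f\otimes\chi$ for the newform attached to the twist of $f$ by $\chi$. Dirichlet characters are primitive, and are viewed as characters of $G_\QQ$ through arithmetic Frobenius elements.

Fix a prime $p$ and an embedding $\overline\QQ\to\overline\QQ_p$. Let $K/\QQ_p$ be a finite extension containing the coefficients and character values under consideration, with ring of integers $\OO$ and uniformizer $\pi$. We write $G_w$ for a decomposition group at a place $w$. For a finite set of primes $\Sigma$, we write $G_\Sigma$ for the Galois group of the maximal extension of $\QQ$ unramified outside $\Sigma$ and $\infty$.

\subsection{Polynomial Maps}\label{poly}
Let $I$ be a finite set, and let $F$ be a function from the subsets of $I$ to an abelian group. Then
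\[F(v)=\sum_{u\subset v}c_u,\qquad c_u=\sum_{v\subset u}(-1)^{|u|-|v|}F(v).\]
We call the $c_u$ the \emph{coefficients} of $F$, and say that $F$ has \emph{degree} at most $D$ if $c_u=0$ for $|u|>D$. This is the degree of $F$ as a multilinear polynomial in the indicators of the conditions $i\in v$. Such an $F$ is determined by its values at sets of size at most $D$.

For example, let $\psi_i$ be $\OO$-valued characters of a finite abelian $p$-group $\Delta$, and let $\theta$ lie in the group ring of $\Delta$ over an $\OO$-algebra. The coefficient $c_u$ of $v\mapsto(\prod_{i\in v}\psi_i)(\theta)$ is divisible by $\pi^{|u|}$. Hence this function has degree less than $m$ modulo $\pi^m$.

The following form of the Chevalley--Warning theorem is well known.
\begin{lemma}\label{CW}
Let $F$ have degree at most $D$ and take values in an abelian group killed by $p^m$ with $h$ generators. If $|I|>hDp^m$, then $F(v)=F(\emptyset)$ for some $v\neq\emptyset$.
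\end{lemma}
\begin{proof}
Embed the group in $(\ZZ/p^m)^h$. Lift the components of $F-F(\emptyset)$ to integer-valued functions $F_j$ of degree at most $D$. The function $\prod_j\binom{F_j-1}{p^m-1}$ has degree less than $|I|$, so the alternating sum of its values is zero. Modulo $p$ it is the indicator of $F(v)=F(\emptyset)$. Hence $\emptyset$ is not the only solution.
\end{proof}

\subsection{Selmer Groups}
For a newform $f$, let $V_f$ be the two-dimensional representation over $K$ denoted $V(f^*)(k/2)$ in \cite{Kato}, where $f^*$ is the complex conjugate of $f$. It is odd and absolutely irreducible, and $V_{f\otimes\chi}=V_f\otimes\chi$. Put $V^*=\Hom(V,K(1))$.

Let $V$ be $V_f$ or $V_f^*$. The local $L$-factors have no pole at the center. By local-global compatibility, $H^0(G_\ell,V)$ and $H^2(G_\ell,V)$ therefore vanish for all primes $\ell$, and $H^1(G_\ell,V)=0$ for $\ell\neq p$. The Bloch--Kato subspace $H^1_f(G_p,V)$ is a line, equal to the kernel of the dual exponential. The lines for $V$ and $V^*$ annihilate each other. Put
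\[\Sel(V)=\ker\big(H^1(G_\Sigma,V)\to H^1(G_p,V)/H^1_f(G_p,V)\big),\]
where $\Sigma$ is any finite set containing $p$ and the ramified primes. Poitou--Tate duality gives
\begin{equation}\label{dual}
\dim\Sel(V)=\dim\Sel(V^*),
\end{equation}
and shows that $H^2(G_\Sigma,V)=0$ when these dimensions are zero.

\subsection{Zeta Elements}
Let $\Lambda=\OO[[X]]$ be the Iwasawa algebra of the cyclotomic $\ZZ_p$-extension of $\QQ$, with $X=0$ the trivial character, and let $\Lambda_K=\Lambda[1/p]$. Let $\bH^i(f)$ be Kato's Iwasawa cohomology of $V_f$ along this extension, a module over $\Lambda_K$. For $\ell\neq p$, let $P_\ell(f)\in\Lambda$ be the Euler factor at $\ell$. If $T\subset V_f$ is a stable lattice, the localization sequence gives
\begin{equation}\label{imprim}
\begin{aligned}
H^1(G_\Sigma,T\otimes\Lambda)[1/p]&=\bH^1(f),\\
\ch H^2(G_\Sigma,T\otimes\Lambda)[1/p]&=\ch\bH^2(f)\prod_{\ell\in\Sigma\setminus\{p\}}P_\ell(f).
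\end{aligned}
\end{equation}
Let $e_f\in\Lambda$ generate the characteristic ideal of $H^2(G_p,T\otimes\Lambda)[1/p]$. Since $H^2(G_p,V_f)=0$, we have $e_f(0)\neq0$. Let $\bz_f\in\bH^1(f)$ be Kato's zeta element, which is defined up to $K^\times$.

\begin{thm}[Kato]\label{kato}
The module $\bH^1(f)$ is free of rank one, $\bH^2(f)$ is torsion, and $\bz_f\neq0$. The image of $\bz_f$ in $H^1(G_p,V_f)/H^1_f$ is nonzero if and only if $L(f)\neq0$. If $\mathfrak d(f)$ denotes the fractional ideal
\[\ch\big(\bH^1(f)/\Lambda_K\bz_f\big)\cdot\big(\ch\bH^2(f)\big)^{-1},\]
then $e_f\mathfrak d(f)\subset\Lambda_K$.
\end{thm}
\begin{proof}
See theorems 12.4 and 12.5(1)--(3) of \cite{Kato}, and also \cite{BT1} for CM forms. These statements hold for every $p$.
\end{proof}

Kato's main conjecture predicts that $\mathfrak d(f)=\Lambda_K$. We say that $f$ \emph{satisfies} \Kp{} if $\mathfrak d(f)$ is prime to $X$.

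\begin{lemma}\label{converse}
If the specialization $\bz_f(0)\in H^1(G_\Sigma,V_f)$ is nonzero, in particular if $L(f)\neq0$, then $f$ satisfies \Kp. If $f$ satisfies \Kp{} and $\Sel(V_f)=0$, then $L(f)\neq0$.
\end{lemma}
\begin{proof}
The quotient $\bH^1(f)/X$ injects into $H^1(G_\Sigma,V_f)$. If $\bz_f(0)\neq0$, the order of $\mathfrak d(f)$ at $X$ is therefore at most zero, and it is at least zero by theorem \ref{kato}. If $\Sel(V_f)=0$, then $H^2(G_\Sigma,V_f)=0$, so $\ch\bH^2(f)$ is prime to $X$. Now \Kp{} gives $\bz_f(0)\neq0$. This class is not in $\Sel(V_f)$, so $L(f)\neq0$.
\end{proof}

We also need the integrality of Kato's Euler system.
\begin{thm}[Kato]\label{euler}
Let $f$ have level $N$. There are a stable lattice $T\subset V_f$, a nonzero $\nu\in\Lambda$, and a finite set $S_f$ consisting of $p$ and of primes not dividing $N$, with the following property.

Let $\Sigma$ be a finite set of primes outside $S_f$ and prime to $N$, and let $\Sigma^+$ be its union with the primes dividing $pN$. Let $\Delta$ be the Galois group of a finite real abelian $p$-extension of $\QQ$ that is unramified outside $\Sigma$ and split at $S_f$. Then there is a class $\bz_\Sigma\in H^1(G_{\Sigma^+},T\otimes\Lambda[\Delta])$ whose image under each character $\chi$ of $\Delta$ generates the same $\Lambda_K$-module as
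\[\nu\prod_{\ell\in\Sigma^+\setminus\{p\}}P_\ell(f\otimes\chi)\cdot\bz_{f\otimes\chi}.\]
Its image under the trivial character is $\prod_{q\in\Sigma}P_q(f)\cdot\bz_\emptyset$.
\end{thm}
\begin{proof}
Take the integral classes (8.1.3) of \cite{Kato} for a suitable symbol in $SL_2(\ZZ)$ and fixed auxiliary integers $c\equiv d\equiv1\pmod N$, and let $S_f$ consist of the primes dividing $pcd$. The last assertion is the norm relation \cite[8.12]{Kato}. The comparison with $\bz_{f\otimes\chi}$ is made as in \cite[13.9--13.10]{Kato}: both classes lie in a free module of rank one, and their dual exponentials are given by theorems 6.6, 9.7 and 12.5(1) there. The element $\nu$ is the factor involving $c$ and $d$. It is independent of $\chi$ because $\chi(c)=\chi(d)=1$.
\end{proof}

\section{Twists of Newforms}
Put $p^*=p$ if $p$ is odd and $p^*=4$ if $p=2$, and fix a power $p^n\geq p^*$. Let $S$ be a finite set of primes containing $p$, and let $M\geq1$. Let $\cP(S,M)$ be the set of primes $q\not\equiv1\pmod{p^M}$ outside $S$ that split completely in
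\[\QQ_S^{(n)}=\QQ(\mu_{2p^n},\ \ell^{1/p^n}:\ell\in S).\]
It is infinite for large $M$. We always discard from it the primes dividing the levels of the forms under discussion.

Let $\cX(S,M)$ be the group of characters of order dividing $p^n$ whose conductor is a product of primes of $\cP(S,M)$. These characters are even, and are trivial on $G_\ell$ for $\ell\in S$. A map $\Phi$ from a subgroup of $\cX(S,M)$ to a finite abelian $p$-group is called \emph{polynomial} if the degree of $v\mapsto\Phi(\prod_{i\in v}\psi_i)$ is bounded uniformly over all finite families $(\psi_i)$ with pairwise coprime conductors.

\subsection{Variation of the Zeta Element}\label{zeta}
In this subsection we prove the following.
\begin{prop}\label{persist}
Suppose that $f$ satisfies \Kp, and let $S\supset S_f$. For every $M$ there is a polynomial map $\Phi$ on $\cX(S,M)$ such that $f\otimes\chi$ satisfies \Kp{} whenever $\Phi(\chi)=\Phi(1)$.
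\end{prop}
\begin{proof}
Let $\Sigma\subset\cP(S,M)$ be finite, and let $\Delta$ be dual to the group of characters in $\cX(S,M)$ unramified outside $\Sigma$. By compactness it suffices to construct $\Phi$ on these characters, with a target and a degree bound independent of $\Sigma$.

Let $C$ be the mapping fiber of
\[R\Gamma(G_{\Sigma^+},T\otimes\Lambda[\Delta])\to R\Gamma(G_\infty,T\otimes\Lambda[\Delta]).\]
Modulo the maximal ideal, its cohomology is finite and lies in degrees $1$ and $2$, by Poitou--Tate. By the Euler characteristic formula, $C$ is represented by a matrix $\Lambda[\Delta]^{a+2}\to\Lambda[\Delta]^a$. Its kernel contains the image $w$ of a generator of $T^{G_\infty}$, and a lift $\tilde\bz$ of $2\bz_\Sigma$. Let $h\in\bigwedge^2\Lambda[\Delta]^{a+2}$ be the vector of signed maximal minors.

Apply a character $\chi$ and work over the principal ideal domain $\Lambda_K$. Then $h(\chi)$ is a generator of the exterior square of the kernel, multiplied by a characteristic element of the cokernel. So \eqref{imprim} and theorem \ref{euler} give
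\begin{equation}\label{ratio}
e_f\,(w\wedge\tilde\bz)(\chi)=y(\chi)\,\nu\,h(\chi),
\end{equation}
where $y(\chi)$ generates $e_f\mathfrak d(f\otimes\chi)$. As $\chi$ is trivial on $G_p$, we may take $e_{f\otimes\chi}=e_f$. Hence $y(\chi)\in\Lambda_K$, and $f\otimes\chi$ satisfies \Kp{} exactly when $y(\chi)(0)\neq0$.

For $q\in\Sigma$, choose a Frobenius element $F_q$ and put
\[\mathbf P_q=\det\big(1-q^{-1}F_q\mid T\otimes\Lambda[\Delta]\big),\qquad \mathbf P=\prod_{q\in\Sigma}\mathbf P_q.\]
Then $\mathbf P_q(\chi)=P_q(f\otimes\chi)$ when $\chi$ is unramified at $q$. Since $q\not\equiv1\pmod{p^M}$, the reduction of $\mathbf P_q(\chi)$ modulo $\pi$ is nonzero and vanishes to order at most $D=2p^M$ at $X=0$.

At $\chi=1$, the localization triangle represents $C$ by a block triangular matrix. One diagonal block is the matrix for $\Sigma=\emptyset$, and the other is square with determinant $\mathbf P(1)$. The coordinates of $h(1)$ thus generate $\mathbf P(1)$ times a fixed nonzero ideal. By the last assertion of theorem \ref{euler}, $y(1)$ is independent of $\Sigma$ up to $\Lambda^\times$.

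Let $\widehat\Lambda$ be the $p$-adic completion of $\Lambda[1/X]$. Apply a suitable $\Lambda$-linear combination of coordinates to \eqref{ratio} and divide by $\mathbf P$. This gives $A,B\in\widehat\Lambda[\Delta]$ with
\[A(\chi)=y(\chi)B(\chi),\qquad B(1)=B_0,\]
where $0\neq B_0\in\Lambda$ is independent of $\Sigma$.

Fix a large $m$. By \eqref{imprim}, both sides of \eqref{ratio} are divisible by the product of the $\mathbf P_q(\chi)$ over the $q\in\Sigma$ at which $\chi$ is unramified. This divisibility holds in $\Lambda$, because the product is prime to $\pi$. So if $\chi$ is ramified at fewer than $m$ primes, $A(\chi)$ and $B(\chi)$ have poles of order at most $m^2D$ modulo $\pi^m$. They have degree less than $m$ modulo $\pi^m$ by section \ref{poly}, so the same bound holds for all $\chi$. Let $\Phi(\chi)$ be the list of the coefficients of $X^i$, for $-m^2D\leq i<m$, in $A(\chi)$ and $B(\chi)$ modulo $\pi^m$.

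Suppose $\Phi(\chi)=\Phi(1)$, and let $\pi^\mu$ exactly divide $B_0$. For $m$ large, $\pi^{\mu+1}$ does not divide $B(\chi)$, so $\pi^\mu y(\chi)\in\Lambda$. It follows that
\[\pi^\mu\big(y(\chi)-y(1)\big)B_0\in(\pi^m,X^m)\Lambda.\]
Looking at the lowest nonzero term of $B_0$, we see that $y(\chi)(0)-y(1)(0)$ tends to zero as $m$ grows, uniformly in $\Sigma$ and $\chi$. The number $y(1)(0)$ is nonzero, with valuation independent of $\Sigma$. So one value of $m$ works for all $\Sigma$.
\end{proof}

\subsection{Blocks of Primes}\label{blocks}
This subsection and the next two are devoted to the following theorem.
\begin{thm}\label{lower}
Let $V_1,\dots,V_s$ be representations of the form $V_f$, with $\Sel(V_1)\neq0$. Let $S$ be a finite set of primes containing $p$. Suppose that at some prime $q_0\notin S$, inertia acts on all the $V_i$ through one scalar character of $p$-power order at least $p^*$. Then there is an $M$ with the following property. For every polynomial map $\Phi$ on $\cX(S,M)[p^*]$, there is a $\chi$ in this group with
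\[\Phi(\chi)=\Phi(1),\qquad\sum_i\dim\Sel(V_i\otimes\chi)<\sum_i\dim\Sel(V_i).\]
\end{thm}

Let $S'$ be the union of $S$ and the primes at which some $V_i$ ramifies. Choose an inertia element $\tau_0$ at $q_0$ acting as a root of unity $\zeta$ of order $p^*$. Put
\[\tau_1=\tau_0^{p^*/p},\qquad\xi=\zeta^{p^*/p},\qquad\varpi=\zeta-1,\qquad\varpi_1=\xi-1.\]
For odd $p$ we have $\tau_1=\tau_0$ and $\xi=\zeta$.

A cohomology class of $V_i$ or $V_i^*$, or of a twist of these by a character unramified at $q_0$, has a unique cocycle vanishing at $\tau_0$. By \eqref{dual} we can choose such cocycles $\alpha$ and $\beta$ for nonzero classes of $\Sel(V_1)$ and $\Sel(V_1^*)$. Let $T=T_1$ be the $\OO$-span of the values of $\alpha$. It is Galois stable, hence a lattice in $V_1$. Scale $\beta$ so that it takes values in $T^*=\Hom(T,\OO(1))$ and is nonzero modulo $\pi$. Choose stable lattices $T_i\subset V_i$ for $i>1$.

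The letter $U$ denotes any one of $T_1,\dots,T_s,T^*$. We put $U(\chi)=U\otimes\chi$ for the $T_i$, and $T^*(\chi)=T^*\otimes\chi^{-1}$.

Let $L$ be the field cut out by $\mu_{2p}$ and all the $U/\pi$. It is unramified at $q_0$. Let $\GA=\FF_p[\Gal(L/\QQ)]$, with $G_\QQ$ acting by left multiplication. Let $\omega$ be the mod $p$ cyclotomic character. The pairing $(\sigma,\sigma')=\delta_{\sigma\sigma'}\omega(\sigma)$ identifies $\GA$ with its Cartier dual. We have $(1,ab)=(a^*,b)$, where $*$ is the anti-involution $\sigma^*=\omega(\sigma)\sigma^{-1}$.

A \emph{marked prime} is a prime $q\in\cP(S,M)$ that splits in $L$, together with the following data:
\begin{itemize}
\item a Frobenius element $F_q\in G_q$, and an element $\tau_q\in G_q$ of inertia generating its pro-$p$ quotient;
\item a character $\chi_q$ of conductor $q$ and $p$-power order, with $\chi_q(F_q)=1$ and with $\zeta_q=\chi_q(\tau_q)$ equal to $\zeta$ or $\xi$;
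\item a cocycle $\kappa_q:G_\QQ\to\GA$, whose class is unramified outside $q$, with $\kappa_q(\tau_q)=1$.
\end{itemize}
We require that $F_q$ act as $\zeta_q$ on each $T_i/p^2$ and as $\zeta_q^{-1}$ on $T^*/p^2$. A \emph{system of blocks} is a finite collection of disjoint, nonempty, finite sets of marked primes such that
\begin{enumerate}
\item[(B1)] $\chi_{q'}(F_q)=1$ for all $q$ and $q'$;
\item[(B2)] $\kappa_{q'}(F_q)=0$ when $q$ and $q'$ lie in different blocks;
\item[(B3)] for each block, the matrix $(\kappa_{q'}(F_q)-\delta_{qq'})_{q,q'}$ is invertible over $\GA$.
\end{enumerate}
We cannot prescribe the diagonal entries $\kappa_q(F_q)$. The next lemma gets around this by linking several primes in a chain.

\begin{lemma}\label{addblock}
There is an integer $b_0$, and for each $h$ an integer $M$, with the following property. Take a system of blocks with union $\Sigma$, and a finite Galois extension $H/\QQ$ unramified outside $S'\cup\Sigma$ whose group has exponent dividing $h$. Let $\theta\in\{\tau_0,\tau_1\}$. Let $s_1,\dots,s_{b_0}$ be commutators of elements of $G_\QQ$ that act trivially on $\mu_{p^\infty}$ and on every $U$.

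Then we can add to the system a block of at most $b_0$ primes $q$, such that $\zeta_q$ is the scalar by which $\theta$ acts on $T$, and $F_q=\theta s_{i(q)}$ on $H$ for distinct indices $i(q)$.
\end{lemma}
\begin{proof}
Let $\GA'$ be the product of the simple quotients of $\GA$ other than those given by the characters $1$ and $\omega$. The involution $*$ preserves this set of quotients. Lift to $\ZZ[G_\QQ]$ the idempotent of $\GA/\operatorname{rad}\GA$ that cuts out $\GA'$, and let $\iota=\sum\iota_\sigma\sigma$ be the square of the lift. The trivial and the cyclotomic character both send $\iota$ to $0$ modulo $p^2$. Write $\tau^\iota=\prod(\sigma\tau\sigma^{-1})^{\iota_\sigma}$, in any order. Put $b_0=|GL_2(\GA')|+2$.

We choose primes $q_1,\dots,q_{b_0}$ in turn. Put $\Sigma_i=\Sigma\cup\{q_1,\dots,q_{i-1}\}$. Let $H_i$ be the compositum of the following fields:
\begin{itemize}
\item $H$, $\QQ_S^{(n)}$, and the fields cut out by the $U/p^2$;
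\item the maximal elementary abelian $p$-extension of $L$ unramified outside $S'\cup\Sigma_i$;
\item for $q'\in\Sigma_i$, the field of $\chi_{q'}$ and $\QQ(\mu_{p^*},q'^{1/p^*})$.
\end{itemize}
The exponent of $\Gal(H_i/\QQ)$ divides a number $h'$ that depends only on $h$ and the fixed data. Take $g\in G_\QQ$ with cyclotomic character $1+2p$, and $M$ with $(1+2p)^{h'}\not\equiv1\pmod{p^M}$. By Chebotarev's theorem, choose a new prime $q=q_i$ with
\[F_q=\theta\,s_i\,\tau_{q_{i-1}}^\iota\,g^{h'}\quad\text{on }H_i(\mu_{p^M}),\]
omitting the third factor when $i=1$. Then $q$ lies in $\cP(S,M)$, splits in $L$, and splits in the fields attached to each $q'\in\Sigma_i$. Choose $\tau_q$ and $\chi_q$, and alter $F_q$ by inertia so that $\chi_q(F_q)=1$. Now (B1) holds. Moreover $\kappa_{q'}(F_q)$ equals $\iota$ when $q'$ is the predecessor of $q$ in the chain, and is zero for the other $q'\in\Sigma_i$.

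We next construct $\kappa_q$. Prescribe local classes $c_w\in H^1(G_w,\GA)$ for $w\in S'\cup\Sigma_i$. By Poitou--Tate duality, there is a class with these localizations, with value $1$ at $\tau_q$, and unramified elsewhere, provided that
\[\sum_w\inv_w(c_w\cup b)+c\cdot(1,b(F_q))=0\quad\text{for all }b\in H^1(G_{S'\cup\Sigma_i},\GA).\]
Here $c\in\FF_p^\times$ is a constant. We have $b(F_q)=b(\theta)+\iota\,b(\tau_{q_{i-1}})$. By local duality the condition can be met with $c_w$ unramified at $q_0$ and at the predecessor of $q$, and zero at all other $w$. The resulting cocycle has $\kappa_q(F_{q'})\in\FF_p^\times\iota^*$ when $q'$ is the predecessor, and $\kappa_q(F_{q'})=0$ for the other $q'\in\Sigma_i$. This gives (B2).

It remains to find an interval of the chain that satisfies (B3). This can be tested in the simple quotients of $\GA$. Under the character $1$, the class $\kappa_q$ becomes a character of conductor $q$. Under $\omega$, it becomes the Kummer class of $\pm q^j$ for some $j$. Both vanish at $F_q$, since $F_q$ fixes the subfield of degree $p$ in $\QQ(\mu_q)$, whose completion is $\QQ_q(q^{1/p})$. So in these quotients the matrix in (B3) is $-1$.

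Over $\GA'$ the matrix is tridiagonal, with invertible entries next to the diagonal. For $1<i<b_0$, the vanishing of its $i$th row on a vector $y$ therefore reads
\[(y_i,y_{i+1})^t=Y_i\,(y_{i-1},y_i)^t,\qquad Y_i\in GL_2(\GA').\]
By the pigeonhole principle, $Y_j\cdots Y_i=1$ for some $i\leq j$. A vector killed by the submatrix for $q_i,\dots,q_j$, extended by $y_{i-1}=y_{j+1}=0$, then has $y_i=y_{j+1}=0$, and so is zero. Hence $\{q_i,\dots,q_j\}$ is the required block.
\end{proof}

The fields $H$ used below have exponents bounded in terms of $T$ and $T^*$ alone. We fix $M$ accordingly, before $\Phi$ is given.

\subsection{Equations for Cocycles}\label{equations}
Take a system of blocks with union $\Sigma$. For a union of blocks $Q$, put $\chi_Q=\prod_{q\in Q}\chi_q$. Let $\cG_Q$ be the Galois group over $\QQ$ of the maximal pro-$p$ extension of $L$ unramified outside $S'\cup Q$. On finite $p$-primary $\cG_Q$-modules it has the same cohomology as $G_{S'\cup Q}$ (see \cite[X.4]{NSW}).

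Fix finitely many elements $g_j\in G_\QQ$ that topologically generate $\cG_\emptyset$. The kernel of $\cG_Q\to\cG_\emptyset$ is normally generated by the $\tau_q$. The Frattini argument, applied to the pro-$p$ subgroup fixing $L$, shows that the $g_j$ and the $\tau_q$ generate $\cG_Q$. Let $\cF_Q$ be the free profinite group on these generators, and let $\cR_Q$ be the kernel of $\cF_Q\to\cG_Q$.

For $Q\subset Q'$, killing the extra generators maps $\cR_{Q'}$ onto $\cR_Q$. Hence an element of $G_\QQ$ has compatible lifts to all the $\cF_Q$, and an element of $\cR_\emptyset$ has compatible lifts to all the $\cR_Q$. We fix such lifts, extend them whenever blocks are added, and omit them from the notation.

The equivariant homomorphisms $\cR_\emptyset\to U/\pi$ form a finite group. Choose finitely many $\rho_j\in\cR_\emptyset$ such that, for each $U$, only the zero homomorphism kills them all. Put $t_q=F_q\tau_qF_q^{-1}\tau_q^{-q}\in\cR_Q$.

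\begin{lemma}\label{complete}
A cocycle $\cF_Q\to U(\chi_Q)/\pi^m$ that vanishes at the $\rho_j$, and at the $t_q$ for $q\in Q$, factors through $\cG_Q$.
\end{lemma}
\begin{proof}
By induction on $m$, it suffices to show that an equivariant homomorphism $\phi:\cR_Q\to U/\pi$ killing these elements is zero. Since $\phi(t_q)=0$, its transgression in $H^2(\cG_Q,U/\pi)$ is locally trivial at each $q\in Q$. By the localization sequence, this class is inflated from $\cG_\emptyset$. So $\phi$ is the sum of a homomorphism coming from $\cR_\emptyset$ and the restriction of a cocycle $z$ on $\cF_Q$. Subtracting $\sum_q\kappa_q\cdot z(\tau_q)$ from $z$ does not change its restriction to $\cR_Q$, and makes it factor through $\cF_\emptyset$. Thus $\phi$ comes from $\cR_\emptyset$. It kills the $\rho_j$, so it is zero.
\end{proof}

Let $z:\cF_Q\to U(\chi_Q)$ be a cocycle and let $q\in Q$. Then $\tau_q$ acts as the scalar $\zeta_q^{\pm1}$, and
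\begin{equation}\label{tame}
z(t_q)=(1-\zeta_q^{\pm1})\big(z(F_q)-u_qz(\tau_q)\big),\qquad u_q=\frac{F_q-1}{\zeta_q^{\pm1}-1}.
\end{equation}
The endomorphism $u_q$ of $U$ is congruent to $1$ modulo $\pi$, and is independent of $Q$ by (B1). We impose two sets of $\OO$-linear equations on $z$:
\begin{enumerate}
\item[(a)] $z(F_q)=u_qz(\tau_q)$ for $q\in Q$;
\item[(b)] $z(\rho_j)=0$, $z(\tau_0)=0$, and the equations saying that the values of $z$ at a fixed finite set of topological generators of $G_p$ are those of a cocycle with class in $H^1_f$.
\end{enumerate}
The list (b) does not depend on $Q$, because $\chi_Q$ is trivial on $G_p$. We call $z$ a \emph{solution} for $Q$ if it satisfies (a) and (b). By lemma \ref{complete}, the solutions form a lattice in $\Sel(U(\chi_Q)\otimes K)$.

The values of $z$ on the free generators are arbitrary. We use the coordinates
\[y_q=z(\tau_q),\qquad x_j=z(g_j)-\sum_{q\in Q}\tilde\kappa_q(g_j)y_q,\]
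where $\tilde\kappa_q(g_j)$ is a fixed endomorphism of $U$ lifting $\kappa_q(g_j)$. The cocycle with $x=0$ is then congruent to $\sum\kappa_qy_q$ modulo $\pi$.

\begin{lemma}\label{solve}
Let $Q$ be a union of blocks, and let $B_1,\dots,B_t$ be blocks outside $Q$. Fix $x$, and fix the $y_q$ for $q\in Q$. For $J\subset\{1,\dots,t\}$ put $B_J=\bigcup_{j\in J}B_j$. Then there is a unique cocycle $z^J:\cF_{Q\cup B_J}\to U(\chi_{Q\cup B_J})$ with these coordinates that satisfies \textup{(a)} for all $q\in B_J$. For each $w\in\cF_\Sigma$, the function $J\mapsto z^J(w)$ has degree at most $m^2+m$ modulo $\pi^m$.
\end{lemma}
\begin{proof}
The value of a cocycle at $w$ is linear in its coordinates. The coefficients are obtained by applying $\chi_{B_J}$ to matrices over a group ring, so they have degree less than $m$ in $J$ modulo $\pi^m$.

Modulo $\pi$, the coefficient of $y_{q'}$ in equation (a) at $q$ is $\kappa_{q'}(F_q)-\delta_{qq'}$. By (B2) and (B3), the equations for the new coordinates can therefore be written
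\[y=\mathrm{pr}_J\big(a(J)+Z(J)y\big).\]
Here $\mathrm{pr}_J$ is the projection onto the blocks in $J$, the entries of $a$ and $Z$ have degree less than $m$ modulo $\pi^m$, and $Z\equiv0\pmod\pi$. The unique solution is $\sum_{i\geq0}(\mathrm{pr}_JZ)^i\mathrm{pr}_Ja$. It has degree at most $m^2$ modulo $\pi^m$.
\end{proof}

In particular, for any $Q$ the equations (a) determine all the $y_q$ in terms of $x$. The equations (b) then become $A_U(Q)x=0$ for a matrix $A_U(Q)$ of fixed size. Modulo $\pi^m$, this matrix has degree at most $m^2+m$ as a function of the set of blocks in $Q$.

\subsection{Lowering the Selmer Rank}\label{lowering}
Suppose that the conclusion of theorem \ref{lower} fails for some $\Phi$. We will derive a contradiction from the reciprocity law for the Brauer group.

Choose $e$ such that the nonzero elementary divisors of every $A_U(\emptyset)$ divide $\pi^e$. Call $Q$ \emph{close} if
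\[\Phi(\chi_Q)=\Phi(1)\quad\text{and}\quad A_U(Q)\equiv A_U(\emptyset)\pmod{\pi^{e+1}}\text{ for all }U.\]
For close $Q$, none of the ranks of these matrices can decrease. By our supposition and \eqref{dual}, none can increase. So the nonzero elementary divisors of $A_U(Q)$ also divide $\pi^e$. Correcting first $y$ and then $x$, we get:
\begin{itemize}
\item[$(*)$] If $Q$ is close and $m\geq e$, a cocycle that satisfies (a) and (b) modulo $\pi^m$ is congruent to a solution modulo $\pi^{m-e}$.
\end{itemize}
Fix $r_0\geq e+2$ larger than the degree bounds for $\Phi$ and for the $A_U$ modulo $\pi^{e+1}$. Fix $m$ with $\pi^m\in p^3\varpi^{r_0+1}\OO$.

We first build a large cube of close twists along which $\alpha$ and $\beta$ extend.
\begin{lemma}\label{cube}
There is an integer $b_1$ such that for every $R$ there is a system of blocks, with all $\zeta_q=\zeta$, that is grouped into disjoint nonempty unions $Q_1,\dots,Q_R$ of at most $b_1$ primes each and has the following properties. For $v\subset\{1,\dots,R\}$, put $Q_v=\bigcup_{i\in v}Q_i$ and $\chi_v=\chi_{Q_v}$.
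\begin{enumerate}
\item Each $Q_v$ is close, and $\chi_v(g_j)=1$ for all $j$.
\item There are solutions $\alpha_v$ for $Q_v$, with $\alpha_\emptyset=\alpha$, such that for $i\in v$ and $q\in Q_i$,
\[\alpha_v(g_j)\equiv\alpha(g_j),\qquad\alpha_v(\tau_q)\equiv\alpha_{\{i\}}(\tau_q)\pmod{\pi^m}.\]
\item For $q\in Q_i$ we have $\alpha_{\{i\}}(\tau_q)\equiv0\pmod\varpi$ and $\alpha(F_q)\equiv0\pmod{p^2}$.
\end{enumerate}
Statements \textup{(2)} and \textup{(3)} also hold for $\beta$.
\end{lemma}
\begin{proof}
Apply lemma \ref{addblock} repeatedly, with $\theta=\tau_0$, with all $s_i=1$, and with $H$ the field cut out by $T$, $T^*$, $\alpha$ and $\beta$ modulo $p^2$. This gives an arbitrarily long sequence of blocks with $\alpha(F_q)\equiv0$ and $\beta(F_q)\equiv0$ modulo $p^2$.

For a union $Q$ of these blocks, let $\alpha^Q$ be the cocycle that satisfies (a) and has the same $x$-coordinates as $\alpha$. Define $\beta^Q$ in the same way. Modulo $\varpi$ the twist is trivial and $\alpha$ satisfies (a). So $\alpha^Q\equiv\alpha\pmod\varpi$ by uniqueness, and likewise for $\beta$.

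Consider the following functions of the set of blocks in $Q$: the values $\Phi(\chi_Q)$ and $\chi_Q(g_j)$; and, modulo $\pi^{m+e}$, the matrices $A_U(Q)$ and the values of $\alpha^Q$ and $\beta^Q$ at the $g_j$ and the $\tau_q$. They all have degree at most some fixed $D$. The values at $\tau_q$ vanish unless $q\in Q$.

Color each set $u$ of at most $D$ blocks by the sizes of its blocks and by the coefficients $c_u$ of these functions, with $q$ running in order over the primes in the blocks of $u$. The number of colors is bounded. By Ramsey's theorem we may pass to a long subsequence on which the color depends only on $|u|$. Cut it into $R$ consecutive runs of $p^a$ blocks, and let $Q_i$ be the union of the $i$th run. Here $a$ is chosen so that $\binom{p^a}{l}$ kills the targets of all our functions for $1\leq l\leq D$.

Consider one of the functions, and a run $Q_i$. If the function is a value at $\tau_q$, assume $q\notin Q_i$. The sets $u$ that agree outside this run and meet it in exactly $l\geq1$ blocks have equal coefficients. There are $\binom{p^a}{l}$ of them. Hence adjoining $Q_i$ does not change the function.

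This proves (1). It also shows that $\alpha^{Q_v}$ satisfies (b), and the congruences in (2), modulo $\pi^{m+e}$. Now $(*)$ gives $\alpha_v$. The same argument gives $\beta_v$.
\end{proof}

For $I\subset\{1,\dots,R\}$ with $|I|\leq r_0+1$, let $\cD_I$ be the local ring of $\OO$-valued functions on the subsets of $I$ whose coefficients satisfy $c_u\in\varpi^{|u|}\OO$. It contains $\varpi^{|I|}$ times every $\OO$-valued function. It carries the linear form
\[\lambda_I:\cD_I\to\OO,\qquad\lambda_I(F)=\varpi^{-|I|}\sum_{v\subset I}(-1)^{|I|-|v|}F(v).\]
Twist $T\otimes\cD_I$ by the $\cD_I^\times$-valued character $(\chi_v)_v$, and $T^*\otimes\cD_I$ by its inverse. The families $\ba=(\alpha_v)_{v\subset I}$ and $\bb=(\beta_v)_{v\subset I}$ are cocycles with values in these two modules. Indeed, their values at the generators lie there by lemma \ref{cube}.

Let $\cN_i$ be the closed normal subgroup of $\cF_{Q_i}$ generated by the $\tau_q$, and let $\cN_i^0$ be the kernel of $\chi_{\{i\}}$ on $\cN_i$.

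\begin{lemma}\label{rich}
For $i\neq i'$, there are $\sigma\in\cN_i^0$ and $\sigma'\in\cN_{i'}^0$ such that
$\varpi^{-2}\langle\alpha_{\{i\}}(\sigma),\beta_{\{i'\}}(\sigma')\rangle$ is a unit.
\end{lemma}
\begin{proof}
Let $\phi$ and $\eta$ be the reductions modulo $\pi$ of $(\alpha_{\{i\}}-\alpha)/\varpi$ and $(\chi_{\{i\}}-1)/\varpi$. Then $\eta$ is additive, and
\[\phi(gh)=\phi(g)+g\phi(h)+\eta(g)\,g\alpha(h).\]
So $\phi$ is a homomorphism on $\cN_i$, and for $\sigma\in\cN_i$ we have
\[g\phi(\sigma)=\phi(g\sigma g^{-1})+\eta(\sigma)\alpha(g).\]
In particular, the span $W\subset T/\pi$ of $\phi(\cN_i^0)$ is Galois stable.

Work modulo $W$. There is a vector $t$ with $\phi=\eta t$ on $\cN_i$, and the second identity gives $\alpha(g)=gt-t$. Then $g\mapsto\phi(g)-\eta(g)gt$ is a cocycle. It vanishes at the $g_j$ and the $\tau_q$, so it is zero. Hence $\phi(F_q)=0$ for $q\in Q_i$. On the other hand, equation (a) and the congruence $\alpha(F_q)\equiv0\pmod{p^2}$ give $\phi(F_q)=\phi(\tau_q)=t$. Thus $t=0$, and $W$ contains all the values of $\alpha$ modulo $\pi$. By the definition of $T$, this means $W=T/\pi$.

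The same argument shows that the corresponding span for $\beta$ and $i'$ contains the values of $\beta$ modulo $\pi$, and so is nonzero. The pairing is perfect, and the lemma follows.
\end{proof}

Fix such $\sigma$ and $\sigma'$ for each pair $i<i'$, and view them in $G_\QQ$. Put
\[a_{ii'}=\varpi^{-2}\langle\alpha_{\{i\}}(\sigma),\beta_{\{i'\}}(\sigma')\rangle,\qquad
b_{ii'}=\varpi^{-2}\langle\alpha_{\{i'\}}(\sigma'),\beta_{\{i\}}(\sigma)\rangle.\]
Since $\zeta$ has order $p^*$, we have $-\zeta^{-1}\not\equiv1\pmod{\varpi_1}$. This is the step that fails for quadratic characters. As $a_{ii'}$ is a unit, each pair satisfies
\begin{equation}\label{good}
a_{ii'}-(-\zeta^{-1})^{r-2}b_{ii'}\not\equiv0\pmod{\varpi_1}
\end{equation}
for at least one $r\in\{r_0,r_0+1\}$. Fix an $r$ for which at least half of the pairs do. Call a set $I$ of size $r$ \emph{good} if it contains such a pair. At least half of the subsets of size $r$ are good.

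Let $I$ be good. The cup product $\lambda_I(\ba\cup\bb)$ has values in $\OO(1)$. Its invariants at the finite places vanish, because $\alpha_v$ and $\beta_v$ are Selmer classes. Also $H^2(\RR,\OO(1))=0$. The ring $\OO/\varpi_1$ is killed by $p$, and $H^2(G_{S'\cup Q_I},\mu_p)$ injects into the product of its localizations. So there is a cochain
\[\gamma_I:G_{S'\cup Q_I}\to(\OO/\varpi_1)(1),\qquad\partial\gamma_I=\lambda_I(\ba\cup\bb)\bmod\varpi_1.\]
Let $G^I\subset G_\QQ$ be the subgroup of elements that, modulo $\varpi_1$, act trivially on the two modules and are killed by $\ba$ and $\bb$. It contains $\tau_1$. On $G^I$ the cochain $\gamma_I$ is a homomorphism. Its kernel is an open normal subgroup of $G_\QQ$, and the exponent of the quotient is bounded independently of $I$, $r$ and $R$. Let $H$ be the compositum of the fixed fields of these kernels, over all good $I$.

\begin{lemma}\label{signal}
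For each good $I$ there is a commutator $s_I$, of the kind allowed in lemma \ref{addblock}, that lies in $G^{I'}$ for every good $I'$. It satisfies $\gamma_I(s_I)\neq0$, and $\gamma_{I'}(s_I)=0$ for $I'\neq I$.
\end{lemma}
\begin{proof}
Take a pair $i<i'$ in $I$ that satisfies \eqref{good}, with its elements $\sigma$ and $\sigma'$. For each other $l\in I$, choose one $\tau_q$ with $q\in Q_l$. Let $\tilde\sigma$ be the iterated commutator $[\tau,[\tau',\dots,\sigma]]$ of these $r-2$ elements with $\sigma$. Put $s_I=[\tilde\sigma,\sigma']$.

Both $\tilde\sigma$ and $\sigma'$ act trivially on $\mu_{p^\infty}$ and on every $U(\chi_v)$. Hence $s_I\in G^{I'}$, and the equation for $\partial\gamma_{I'}$ gives $\gamma_{I'}(s_I)=-\lambda_{I'}(F)$, where
\[F(v)=\langle\alpha_v(\tilde\sigma),\beta_v(\sigma')\rangle-\langle\alpha_v(\sigma'),\beta_v(\tilde\sigma)\rangle.\]
If $g$ acts trivially, a cocycle $z$ satisfies $z([\tau,g])=(\tau-1)z(g)$. So $F(v)=0$ unless $v\supset I$, which settles the case $I'\neq I$. For $v=I$, each commutator multiplies $\alpha_I$ by $\varpi$ and $\beta_I$ by $\zeta^{-1}-1=-\zeta^{-1}\varpi$. By lemma \ref{cube}, $\alpha_I$ and $\beta_I$ agree modulo $\pi^m$ with $\alpha_{\{i\}}$ and $\beta_{\{i\}}$ on $\cF_{Q_i}$, and similarly for $i'$. Thus $\lambda_I(F)$ is congruent modulo $\varpi_1$ to the left side of \eqref{good}.
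\end{proof}

We can now finish the proof of theorem \ref{lower}.
\begin{proof}[Proof of theorem \ref{lower}]
\emph{The last twist.} Apply lemma \ref{addblock} with the field $H$ and with $\theta=\tau_1$. We obtain further blocks $B_1,\dots,B_t$, where $t=\lfloor\binom Rr/2b_0\rfloor$. Their primes have $\zeta_q=\xi$ and
\[F_q=\tau_1s_{I(q)}\quad\text{on }H,\]
for pairwise distinct good sets $I(q)$. For each such $q$, the function $\eta_q=(\chi_q-1)/\varpi_1$ is, modulo $\varpi_1$, a ramified character with values in $\FF_p$. Fix a generator of $\mu_p$. By local duality there is a $c_q\in\FF_p^\times$ with
\[\inv_q(\eta_q\cup\gamma)=c_q\gamma(F_q)\]
for every unramified homomorphism $\gamma:G_q\to(\OO/\varpi_1)(1)$.

For $J\subset\{1,\dots,t\}$ put $\psi=\chi_{B_J}$. Let $\alpha_v^J$ and $\beta_v^J$ be the cocycles that lemma \ref{solve} produces from the coordinates of $\alpha_v$ and $\beta_v$. Put $\Pi=\varpi_1\varpi^r$. Let $\mathcal E$ be the finite set consisting of the $\rho_j$, the element $\tau_0$, a complex conjugation, and topological generators of $G_\ell$ for each $\ell\in S'$, including those used in (b). We require that
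\begin{enumerate}
\item[(i)] $\psi$ is trivial on $G_\ell$ for $\ell\in S'$, and $\sum_{q\in B_J}c_q=0$;
\item[(ii)] $Q_v\cup B_J$ is close for $|v|<r$;
\item[(iii)] $\alpha_v^J\equiv\alpha_v$ and $\beta_v^J\equiv\beta_v$ modulo $\Pi$ on $\mathcal E$, for $|v|<r$;
\item[(iv)] the same congruences hold at $F_q$ for all $q\in Q_1\cup\dots\cup Q_R$, for $|v|<r-1$.
\end{enumerate}
Since $|Q_i|\leq b_1$, these are $O(R^{r-1})$ conditions of the form $F(J)=F(\emptyset)$. Their degrees and targets are bounded independently of $R$. But $t$ grows like $R^r$. So for large $R$, lemma \ref{CW} gives a nonempty $J$ satisfying all of them. By (ii) and the choice of $r_0$, every $Q_v\cup B_J$ is close.

Pick $q_1\in B_J$. Put $I=I(q_1)$, $\lambda=\lambda_I$ and $\gamma=\gamma_I$. From now on $v\subset I$, and $\sum^\pm$ denotes the sum over such $v$ with the signs $(-1)^{r-|v|}$.

\emph{Approximate and exact cocycles.} The equations (a) at $B_J$ can be solved uniquely over the local ring $\cD_I$ and over its quotients. The families $\ba$ and $\bb$ satisfy them modulo $\varpi_1\cD_I$, since $F_q\in G^I$. Hence
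\begin{equation}\label{glue}
(\alpha_v^J)_v\equiv\ba,\qquad(\beta_v^J)_v\equiv\bb\pmod{\varpi_1\cD_I}.
\end{equation}
So the coefficient $c_u$ of $v\mapsto\alpha_v^J(w)-\alpha_v(w)$ is divisible by $\varpi_1\varpi^{|u|}$, and likewise for $\beta$. It follows that for all $v\subset I$, the congruences (iii) hold modulo $\Pi$ and the congruences (iv) hold modulo $\Pi/\varpi$.

Thus $\alpha_v^J$ and $\beta_v^J$ satisfy (b) modulo $\Pi$. They satisfy (a) modulo $\Pi/\varpi$ at $Q_v$, and exactly at $B_J$. By \eqref{tame} and lemma \ref{complete}, they are Galois cocycles modulo $\Pi$. By $(*)$ there are solutions $\beta'_v$ for $Q_v\cup B_J$ with
\[\beta'_v\equiv\beta_v^J\pmod{\Pi/\varpi\pi^e}.\]
In particular $\beta'_v\equiv\beta_v\pmod{\varpi_1}$.

Let $G=G_{S'\cup Q_I\cup B_J}$. Compose the $\alpha_v^J$ with one continuous section of $\cF_{Q_I\cup B_J}\to\cG_{Q_I\cup B_J}$ that preserves the identity. This gives cochains $\alpha'_v$ on $G$. By \eqref{glue},
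\[(\alpha'_v)_v=\ba+\varpi_1\boldsymbol\phi\]
for a cochain $\boldsymbol\phi$ with values in $T\otimes\cD_I$. By (iii) we can arrange that $\boldsymbol\phi=0$ on $G_\infty$, without changing any $\alpha'_v$ modulo $\Pi$.

\emph{Two global classes.} The integral $2$-cocycle $o_v=\Pi^{-1}\partial\alpha'_v$, with values in $T(\chi_v\psi)$, vanishes on $G_\infty$. The group $H^3(G,\OO(1))$ injects into $H^3(G_\infty,\OO(1))$. So $o_v\cup\beta'_v=\partial h_v$ for an $\OO(1)$-valued cochain $h_v$. Put $h=\sum^\pm h_v$. Then
\[C=\Pi^{-1}\sum\nolimits^\pm\alpha'_v\cup\beta'_v-h\]
is a $2$-cocycle with values in $K(1)$.

Put $\eta=(\psi-1)/\varpi_1$. Comparing the coboundary operators with and without the twist by $\psi$, we find
\[(\varpi^ro_v)_v\equiv\partial\boldsymbol\phi+\eta\cup\ba\pmod{\varpi_1\cD_I}.\]
Take the cup product with $\bb$, apply $\lambda$, and use $\beta'_v\equiv\beta_v$. This gives
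\[\partial h\equiv\partial\lambda(\boldsymbol\phi\cup\bb)+\eta\cup\partial\gamma\pmod{\varpi_1}.\]
Hence
\[\overline C=\lambda(\boldsymbol\phi\cup\bb)-\eta\cup\gamma-h\]
is a $2$-cocycle with values in $(\OO/\varpi_1)(1)$. We compare the local invariants of $C$ and $\overline C$.

\emph{Places in $S'\cup Q_I$.} For such a place $w$, the character $\psi$ is trivial on $G_w$ by (i) and (B1). Congruences at generators of $G_w$ therefore hold on all of $G_w$. So on this group
\[\alpha'_v\equiv\alpha_v\pmod{\Pi/\varpi},\qquad\beta'_v\equiv\beta_v\pmod{\Pi/\varpi\pi^e}.\]
On $G_w$ we can write
\[C=\Pi^{-1}\sum\nolimits^\pm\alpha_v\cup\beta'_v+\big(\lambda(\boldsymbol\phi\cup\bb)-h\big)+\Pi^{-1}\sum\nolimits^\pm(\alpha'_v-\alpha_v)\cup(\beta'_v-\beta_v).\]
The first term has invariant zero, since it pairs localizations of Selmer classes. The last term is divisible by $\varpi_1\varpi^{r-2}\pi^{-e}$, hence by $\varpi_1$. So $\inv_wC$ is integral, and it reduces to $\inv_w\overline C$.

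\emph{Places in $B_J$.} For $q\in B_J$ we have $\alpha_v^J(t_q)=0$. So there is an exact cocycle $\alpha''_v$ on $G_q$ that is congruent to $\alpha'_v$ modulo $\Pi$. On $G_q$,
\[C=\Pi^{-1}\sum\nolimits^\pm\alpha''_v\cup\beta'_v+\sum\nolimits^\pm\frac{\alpha'_v-\alpha''_v}{\Pi}\cup\beta'_v-h.\]
The first term has invariant zero, since the local $H^1$ vanishes over $K$. As $G_q\subset G^I$, both $\bb$ and the $\beta'_v$ vanish on $G_q$ modulo $\varpi_1$. So $\inv_qC$ is integral, and
\[\inv_q\overline C\equiv\inv_qC-\inv_q(\eta_q\cup\gamma)=\inv_qC-c_q\gamma(F_q).\]

\emph{The real place.} On $G_\infty$, the cocycle $\overline C$ is the reduction of the integral cocycle $-h$. It is trivial there because $H^2(\RR,\OO(1))=0$.

The invariants of $C$ sum to zero, and so do those of $\overline C$. Using (i) and lemma \ref{signal}, we conclude that
\[0=\sum_{q\in B_J}c_q\gamma(F_q)=\gamma(\tau_1)\sum_{q\in B_J}c_q+\sum_{q\in B_J}c_q\gamma(s_{I(q)})=c_{q_1}\gamma_I(s_I)\neq0.\]
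This contradiction proves the theorem.
\end{proof}

\subsection{Nonvanishing}\label{nonvan}
We now combine proposition \ref{persist} with theorem \ref{lower}.
\begin{prop}\label{primepower}
Let $f_1,\dots,f_s$ satisfy \Kp, let $p^n\geq3$, and let $S$ be a finite set of primes. Then there is a character $\chi$ of order $p^n$, with $\chi(\ell)=1$ for $\ell\in S$, such that $L(f_i\otimes\chi)\neq0$ for all $i$. If $p$ is odd, we can arrange that $L(f_i\otimes\chi^{p^j})\neq0$ for all $i$ and all $0\leq j<n$.
\end{prop}
\begin{proof}
Enlarge $S$ to contain the sets $S_{f_i}$ and the primes dividing the levels. Let $Y$ be the set of characters $\chi$ of order $p^n$, with $\chi(\ell)=1$ for $\ell\in S$, such that all the forms $f_i\otimes\chi^{p^j}$ with $0\leq j<n$ satisfy \Kp.

The set $Y$ is nonempty. To see this, let $\Phi_i$ be the maps of proposition \ref{persist}, for a large $M$. Apply lemma \ref{CW} to $\chi\mapsto(\Phi_i(\chi^{p^j}))_{i,j}$ and to sufficiently many characters of order $p^n$ with distinct prime conductors in $\cP(S,M)$.

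Put $d_j(\chi)=\sum_i\dim\Sel(V_{f_i}\otimes\chi^{p^j})$. If $p$ is odd, choose $\chi\in Y$ with $(d_{n-1},\dots,d_0)$ lexicographically minimal. If $p=2$, consider only $j=0$, and minimize $d_0$. By lemma \ref{converse}, it suffices to show that the $d_j$ under consideration vanish.

Suppose $d_j(\chi)\neq0$. Let $q_0$ be a prime at which the restriction of $\chi$ to inertia has order $p^n$. Let $S_1$ be the union of $S$ and the sets $S_g$, for the forms $g=f_i\otimes\chi^{p^l}$ with $l<n$. The prime $q_0$ divides the levels of all these forms, so $q_0\notin S_1$. Hence theorem \ref{lower} applies to $S_1$ and the representations $V_{f_i}\otimes\chi^{p^j}$, and it supplies an $M$.

For each character $\psi\in\cX(S_1,M)[p^*]$ of prime conductor, choose $\tilde\psi\in\cX(S_1,M)$ with the same conductor and with $\tilde\psi^{p^j}=\psi$. Extend this choice multiplicatively over coprime conductors. Proposition \ref{persist}, applied to the forms $g$, gives a polynomial map $\Phi$ such that $\Phi(\psi)=\Phi(1)$ implies $\chi\tilde\psi\in Y$. Theorem \ref{lower} gives such a $\psi$ with $d_j(\chi\tilde\psi)<d_j(\chi)$. For odd $p$ we have $\psi^p=1$, so the $d_l$ with $l>j$ do not change. This contradicts minimality.
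\end{proof}

\begin{thm}\label{orderd}
Let $f_1,\dots,f_s$ be newforms and let $d\geq3$. Suppose that all the $f_i$ satisfy \Kp{} for one prime $p$ with $p^*\mid d$. Then there are infinitely many characters $\chi$ of order $d$, with conductor prime to any given integer, such that
\[L(f_1\otimes\chi)\cdots L(f_s\otimes\chi)\neq0.\]
In particular, this holds for every $d\geq3$ if all the $L(f_i)$ are nonzero.
\end{thm}
\begin{proof}
It suffices to find one $\chi$ with conductor prime to a given integer. We construct its primary components one at a time, with conductors prime to each other and to the levels. Proposition \ref{primepower} gives the $p$-component. The twisted forms have nonzero central values, so by lemma \ref{converse} they satisfy our condition at every prime. Repeating the argument gives all the other components, except for a component of order exactly $2$.

If that component is needed, we construct it last, by the method of orderly primes \cite{KN}. At this stage we have forms $g_i=f_i\otimes\chi'$ with $L(g_i)\neq0$, where $\chi'\neq1$ has odd order. Work $2$-adically, and take an inertia element at a prime of the conductor of $\chi'$ on which $\chi'$ is nontrivial. It acts trivially on the $V_{f_i}$ and on $\mu_4$. Chebotarev's theorem thus gives infinitely many primes $q\equiv1\pmod4$ at which the central Euler factor of every $g_i$ is congruent to the unit $(1-\chi'(q))^2$.

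Consider the Mazur--Tate element of $g_i$ at a product of such primes. Its denominators are bounded independently of the primes. Its value at the trivial character is a unit times the algebraic part of $L(g_i)$. Its value at a quadratic character $\psi$ is a multiple of $L(g_i\otimes\psi)$ (see \cite{MTT}). Lemma \ref{CW}, applied modulo a fixed large power of $2$, now gives a $\psi\neq1$ at which all these values are nonzero.

The last assertion follows from lemma \ref{converse}, since every $d\geq3$ is divisible by some $p^*$.
\end{proof}

\begin{thm}\label{groups}
Let $f_1,\dots,f_s$ be newforms with nonzero central values, and let $G$ be a nontrivial finite abelian group of odd order. Then there are infinitely many Galois extensions $F/\QQ$ with group $G$ such that $L(f_i\otimes\chi)\neq0$ for all $i$ and all characters $\chi$ of $\Gal(F/\QQ)$. They can be chosen split at any given finite set of primes.
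\end{thm}
\begin{proof}
By a theorem of Shimura \cite{Shimura}, the nonvanishing of $L(f)$ is invariant under Galois conjugation of $f$. We may therefore assume that our list is stable under conjugation. If $G$ is cyclic of order $p^n$, take $\chi$ as in proposition \ref{primepower}. Every nontrivial power of $\chi$ is conjugate to some $\chi^{p^j}$, so the field of $\chi$ has the required property.

In general, treat the cyclic factors of prime power order one at a time. After each step, add to the list all the twists obtained so far, and add to $S$ the primes that have ramified. The fields so obtained are linearly disjoint, and their compositum has group $G$. Enlarging $S$ gives infinitely many $F$.
\end{proof}

\begin{cor}
Let $A/\QQ$ be a quotient of some $J_1(N)$ with $L(A,1)\neq0$, and let $G$ be a nontrivial finite abelian group of odd order. Then $L(A/F,1)\neq0$ and $A(F)$ is finite for infinitely many Galois extensions $F/\QQ$ with group $G$.
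\end{cor}
\begin{proof}
Apply theorem \ref{groups} to the newforms occurring in $A$. The finiteness of $A(F)$ follows from \cite[corollary 14.3]{Kato}.
\end{proof}

\section{Twists of Elliptic Curves}\label{curves}
Let $E/\QQ$ be an elliptic curve, and let $f$ be its newform. We go through the cases in which theorem \ref{orderd} can be applied.

\subsection{Even Order}
There are infinitely many quadratic characters $\psi$ with $L(f\otimes\psi)\neq0$ (see \cite{FH}). This settles $d=2$. For even $d\geq4$, fix one such $\psi$ and apply theorem \ref{orderd} to $f\otimes\psi$. If $\chi$ has order $d$ and conductor prime to that of $\psi$, then $\psi\chi$ also has order $d$. The argument applies equally to every newform with trivial character.

\subsection{Analytic Rank at Most One}
If $L(E,1)\neq0$, theorem \ref{orderd} applies for all $d\geq3$. Suppose instead that $L(E,s)$ has a simple zero at $s=1$, and that $p$ is an odd prime of good or multiplicative reduction. Bertolini, Darmon and Venerucci \cite{BDV} proved that the logarithm of $\bz_f(0)$ at $p$ is then a nonzero multiple of the square of the logarithm of a point of infinite order. So $\bz_f(0)\neq0$, and $f$ satisfies \Kp{} by lemma \ref{converse}.

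\subsection{Complex Multiplication}
Burungale and Tian \cite[theorem 2.6]{BT1} proved that $\mathfrak d(f)=\Lambda_K$ for every CM newform and every prime $p$. So a CM curve satisfies \Kp{} for all $p$, whatever its rank.

\subsection{Ordinary Primes}
Let $p\geq5$ be a prime of good ordinary reduction with $E[p]$ irreducible. Burungale, Castella and Skinner \cite{BCS} proved Mazur's main conjecture for $E$ after inverting $p$. By \cite[17.13]{Kato}, this is equivalent to $\mathfrak d(f)=\Lambda_K$.

\medskip
Together these cases give the following.
\begin{thm}\label{summary}
Let $E/\QQ$ be an elliptic curve of conductor $N$, and let $d\geq2$. Then $L(E,\chi,1)\neq0$ for infinitely many Dirichlet characters $\chi$ of order $d$ in each of the following cases:
\begin{enumerate}
\item $d$ is even;
\item $L(E,1)\neq0$;
\item $E$ has complex multiplication;
\item $E$ has analytic rank one, and $p^2\nmid N$ for some prime $p\mid d$;
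\item $d$ is divisible by a prime $p\geq5$ of good ordinary reduction with $E[p]$ irreducible;
\item more generally, the newform of $E$ satisfies \Kp{} for some prime $p\mid d$.
\end{enumerate}
\end{thm}

Two questions are left open. For odd $d$ and a non-CM curve with $L(E,1)=0$, outside cases (4) and (5), we obtain the result only under \Kp{} at a prime dividing $d$. Also, theorem \ref{lower} does not treat quadratic characters, and for this reason theorem \ref{orderd} excludes $d=2$ and theorem \ref{groups} excludes groups of even order.

\end{document}
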